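\documentclass[11pt,oneside]{amsart}
\usepackage[margin=2.3cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem*{mainagain}{Theorem \ref{th:main}}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\sm}{\setminus}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Thom}{Th}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Thom Spaces and Free Summands of Stably Free Modules}
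\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Gant and Williams proved that the projection of Stiefel varieties $V_r(\A^n)\to V_1(\A^n)$ has a right inverse over $\bar\Q$ exactly when the James number $b_r$ divides $n$. We give a short proof that needs no spectral sequence, motivic cohomology or suspension theorem. It rests on three explicit maps and a calculation with truncated polynomials. The right inverse is obtained over $\Z$. Thus, when $b_r\mid n$, a stably free module of type $(n,n-1)$ over any commutative ring has a free summand of rank $r-1$.
\end{abstract}

\maketitle

\section{Introduction}

A module $P$ over a commutative ring $R$ is \emph{stably free of type $(n,n-1)$} when $P\oplus R\cong R^n$. The free summands of such modules are governed by the Stiefel varieties $V_r(\A^n)=\GL(n)/\GL(n-r)$. We regard a point of $V_r(\A^n)$ as a pair $(A,C)$ of matrices, of sizes $n\times r$ and $r\times n$, with $CA=I_r$. Keeping the first column of $A$ and the first row of $C$ defines
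\[ \rho: V_r(\A^n)\to V_1(\A^n). \]

The \emph{James number} $b_r$ is the positive integer with $p$-adic valuations
\begin{equation}\label{eq:james}
v_p(b_r)=\max\{\,s+v_p(s) \mid s\ge 1,\ s(p-1)\le r-1\,\},
\end{equation}
where the maximum of the empty set is $0$. The topological counterpart of $\rho$ is $U(n)/U(n-r)\to S^{2n-1}$. It has a section only if $b_r\mid n$, by Atiyah and Todd \cite{AT}, and this condition is sufficient, by Adams and Walker \cite{AW}. Raynaud \cite{Raynaud} took up the algebraic problem and showed that the condition is necessary in characteristic $0$. Gant and Williams studied $r=3,4$ in \cite{GW1}. In the last of the four main theorems of \cite{GW2}, they proved that for $2\le r\le n-2$ the map $\rho$ has a right inverse over $\bar\Q$ if and only if $b_r\mid n$. We prove that theorem in a stronger form.

\begin{thm}\label{th:main}
Let $2\le r\le n$. If $b_r\mid n$, then $\rho:V_r(\A^n)\to V_1(\A^n)$ has a right inverse over $\Z$, and hence over every commutative ring. Over a field of characteristic $0$, it has a right inverse only if $b_r\mid n$.
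\end{thm}

\begin{corollary}\label{cor:modules}
Let $2\le r\le n$ with $b_r\mid n$. Over any commutative ring, every stably free module of type $(n,n-1)$ has a free summand of rank $r-1$.
\end{corollary}

The proof in \cite{GW2} shows that complex realization is injective on the homotopy group containing the obstruction, and then invokes \cite{AW}. Injectivity depends on the motivic Adams--Novikov spectral sequence, the norm-residue theorem, the calculation of the rational motivic sphere, Morel's theory of homotopy sheaves, and the $\PP^1$-Freudenthal theorem of Asok, Bachmann and Hopkins. We use none of these, and we do not use \cite{AW}. The other three main theorems of \cite{GW2}, which describe motivic homotopy groups, are neither needed nor reproved here.

Our plan comes from James \cite{James} and Atiyah \cite{Atiyah}. Call a vector bundle on (an affine model of) $\PP^{r-1}$ \emph{reducible} if the top cell of its Thom space splits off. To construct a right inverse of $\rho$, it is enough to show that $\OO(1)^{\oplus(n-r)}$ is reducible. The stable normal bundle of $\PP^{r-1}$ is reducible, by a collapse map. We pass from one of these bundles to the other by exchanging summands:
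\begin{equation}\label{eq:moves}
M\ \leftrightarrow\ M^{-1},\qquad\qquad M^a\oplus M^b\ \leftrightarrow\ M^{ab}\oplus M.
\end{equation}
Here $M$ is a line bundle, exponents denote tensor powers, and $a,b$ are coprime positive integers. These exchanges preserve the \emph{unstable} homotopy type of the Thom space, with no prime inverted. They also preserve the rank, so there is never anything to desuspend.

\subsection{Outline}
Section \ref{sec:james} is pure algebra, and explains where formula \eqref{eq:james} comes from. Section \ref{sec:thom} justifies the exchanges \eqref{eq:moves} and constructs the collapse map. Section \ref{sec:application} turns reducibility into a right inverse and proves Theorem \ref{th:main}.

\subsection{The base ring}
We work in the Morel--Voevodsky homotopy category over $\Z$ \cite{MV}, and ``equivalence'' means $\A^1$-weak equivalence. Unions and quotients are formed in Nisnevich sheaves, so a quotient by a subobject is a homotopy cofibre. We write $\Sigma$ for $S^1\wedge-$, $\Thom(E)=E/(E\sm0)$ for a Thom space, and $T^m=\A^m/(\A^m\sm0)$. Recall that $T=T^1\simeq\Sigma\Gm$.

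We use Zariski excision and Mayer--Vietoris freely. In particular, a map over a scheme is an equivalence if it is one over every intersection of members of a finite open cover. So an \emph{affine bundle}, meaning a Zariski-locally trivial bundle of affine spaces, is an equivalence. The construction relies on three general theorems.
\begin{itemize}
\item \emph{Purity} \cite[\S3, Thm.~2.23]{MV}. For a closed immersion $Y\subset X$ of smooth schemes with normal bundle $N$, there is a zigzag of equivalences $X/(X\sm Y)\simeq\Thom(N)$, natural under restriction to open subschemes of $X$.
\item \emph{Representability} \cite[Thm.~1]{AHW}. For $X$ smooth and affine over $\Z$, the tautological bundle on the infinite Grassmannian identifies $[X,\Gr_m]$ with the set of isomorphism classes of rank-$m$ vector bundles on $X$.
\item \emph{Stability} (Serre and Bass, see \cite[Ch.~IV]{Bass}). On a connected noetherian affine scheme of dimension $d$, every class in $K_0$ of rank greater than $d$ is represented by a vector bundle, unique up to isomorphism.
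\end{itemize}

\subsection{Attributions}
The map in Lemma \ref{lem:cusp} is an algebraic version of a circle-equivariant map of degree one due to Meyerhoff and Petrie \cite{MP}; see also \cite[Ch.~9]{tD} for such relations among representations. It stands in for the Adams conjecture, whose motivic form \cite{AERY} is a stable statement. The exchange of $M$ with $M^{-1}$ is known \cite{Rondigs}, as is the formula of Lemma \ref{lem:power} \cite{Morel,DI}. Proposition \ref{pr:collapse} is a variant of Voevodsky's collapse map \cite[\S2]{Voevodsky}; see also \cite[\S5]{Hoyois}. Proposition \ref{pr:section} uses the classical reflection map, which was studied motivically in \cite{Williams}, and its last paragraph follows \cite[Prop.~2.4]{Raynaud} and \cite[\S4]{GW1}. Section \ref{sec:james} is a version of the classical calculation of the $J$-order of the Hopf bundle \cite{AW,Lam}. We prove each of these statements in the form we need.

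\section{James numbers}\label{sec:james}

Fix $r\ge2$. In the ring $\Z[x]/(x^r)$, put $L=1+x$ and $I=(x)$. Let $\Lambda\subset I$ be the subgroup generated by the elements
\begin{equation}\label{eq:generators}
M-M^{-1},\qquad\qquad M^{ab}+M-M^a-M^b,
\end{equation}
where $M=L^j$ with $j\in\Z$, and $a,b$ are coprime positive integers.

\begin{lemma}\label{lem:basis}
Let $p$ be a prime. Put $q=p$ if $p$ is odd and $q=8$ if $p=2$. Let $\psi$ be a $\Z_p$-algebra endomorphism of $R=\Z_p[z]/(z^{m+1})$ with $\psi z=z(1+qw)$ for some unit $w\in R$. Then $\frac1{qs}(\psi-1)z^s$ is $z^s$ times a unit of $R$. In particular, these elements for $1\le s\le m$ form a $\Z_p$-basis of $zR$.
\end{lemma}
\begin{proof}
We have $(1+qw)^s-1=qs\big(w+\sum_{i\ge2}\binom{s-1}{i-1}\frac{q^{i-1}}{i}w^i\big)$, and $q^{i-1}/i\in p\Z_p$ for $i\ge2$.
\end{proof}

\begin{proposition}\label{pr:james}
If $b_r\mid n$, then $n(L-1)\in\Lambda$.
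\end{proposition}
\begin{proof}
It suffices to show that $nx\in\Lambda_p$ for each prime $p$, where the subscript denotes $-\otimes\Z_p$. For $k\in\Z_p$, let $\psi^k$ be the algebra endomorphism of $\Z_p[x]/(x^r)$ given by $L\mapsto L^k$. It depends continuously on $k$, these endomorphisms commute, and $\psi^kx^j=k^jx^j+(\text{higher terms})$. In particular $\psi^p-1$ is invertible on $I_p$. The second element of \eqref{eq:generators} is $(\psi^a-1)(\psi^b-1)(M-1)$, and the elements $M-1$ span $I$. Taking $(a,b)=(k,p)$, we obtain
\begin{equation}\label{eq:adams}
(\psi^k-1)I_p\subset\Lambda_p
\end{equation}
for positive integers $k$ prime to $p$, and then by continuity for all $k\in\Z_p^\times$.

\smallskip
\emph{Suppose $p$ is odd.} Let $\mu\subset\Z_p^\times$ be the group of $(p-1)$-st roots of unity, and consider the $\mu$-invariant elements
\[ \xi=\frac1{p-1}\sum_{\zeta\in\mu}\psi^\zeta x,\qquad\qquad y=\prod_{\zeta\in\mu}\psi^\zeta x=-x^{p-1}+\cdots. \]
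By \eqref{eq:adams}, $x\equiv\xi \pmod{\Lambda_p}$. The lowest term of a nonzero invariant has degree divisible by $p-1$. Hence the invariants in $I_p$ have basis $y,\dots,y^m$, where $m=\lfloor\frac{r-1}{p-1}\rfloor$.

Take $k=1+p$. Then $\psi^ky$ is invariant, so it equals $k^{p-1}y$ plus a $\Z_p$-combination of higher powers of $y$. Since $v_p(k^{p-1}-1)=1$, Lemma \ref{lem:basis} applies to $\psi^k$ and $z=y/p$. As $\xi\in pzR$, there are $c_s\in\Z_p$ such that
\[ n\xi=\sum_{s=1}^m c_s\,\frac{n}{s\,p^s}\,(\psi^k-1)y^s. \]
The fractions lie in $\Z_p$ by \eqref{eq:james}, so $n\xi\in\Lambda_p$.

\smallskip
\emph{Suppose $p=2$.} Put $m=\lfloor r/2\rfloor$. In the Laurent polynomial ring $\Z_2[L^{\pm1}]$, put $y=L+L^{-1}-2=x^2/L$. The elements $L^j+L^{-j}-2$ with $j\ge1$ form a basis of $y\Z_2[y]$, so we may define a linear map
\[ \theta:y\Z_2[y]\to I_2/\Lambda_2,\qquad L^j+L^{-j}-2\mapsto L^j-1. \]
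By \eqref{eq:adams}, we have $\theta\psi^3=\theta$, and $\theta(u+\psi^{-1}u)=u$ for every Laurent polynomial $u$ vanishing at $L=1$. Taking $u=xy^{s-1}$ gives $\theta(y^s)=xy^{s-1}$. Thus $\theta(y)=x$, and $\theta(y^s)=0$ for $s>m$. Taking $u=y^m$ gives $\theta(2y^m)=0$ when $r=2m$.

We may therefore work modulo $y^{m+1}$. We have $\psi^3y=y(3+y)^2$, so $z=y/4$ satisfies $\psi^3z=z\big(1+8(1+3z+2z^2)\big)$. By Lemma \ref{lem:basis}, there are $c_s\in\Z_2$ such that
\[ ny=4nz=\sum_{s=1}^m c_s\,\frac{n}{2s\cdot 2^{2s}}\,(\psi^3-1)y^s. \]
When $2s\le r-1$, the fraction lies in $\Z_2$ by \eqref{eq:james}, so $\theta$ kills the $s$-th term. The only other possibility is $2s=2m=r$. By the lemma, that term is a $\Z_2$-multiple of $4nz^m=(n/2^{r-1})\cdot2y^m$. Since $2^{r-1}\mid b_r$, it too is killed by $\theta$. Hence $nx=\theta(ny)=0$ in $I_2/\Lambda_2$.
\end{proof}

\section{Thom spaces over projective space}\label{sec:thom}

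\subsection{Definitions}
Let $B$ be the scheme of idempotent $r\times r$ matrices $e$ of rank one. It is smooth, affine and connected, of Krull dimension $2r-1$. The map $e\mapsto\im e$ is an affine bundle $B\to\PP^{r-1}$. Write $\ell\subset\OO^r$ for the line bundle $\im e$, and $L$ for its dual. Then $K_0(B)=K_0(\PP^{r-1})=\Z[x]/(x^r)$ with $L=1+x$, so we may view $\Lambda$ as a subgroup of $K_0(B)$. Let $\delta$ be the first standard basis vector, and let $F\subset B$ be the fibre over the line it spans.

\begin{definition}
A vector bundle $E$ on $B$ is \emph{reducible} if the quotient map
\[ c_E:\Thom(E)\to\Thom(E)/\Thom(E|_{B\sm F}) \]
has a right inverse in the pointed homotopy category.
\end{definition}

If $E$ is reducible, then so is $E\oplus\OO$, because $c_{E\oplus\OO}=c_E\wedge T$.

\subsection{Exchanging summands}
Let $\phi_m$ and $\epsilon$ be the self-maps of $T$ induced by $u\mapsto u^m$ and $u\mapsto-u$.

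\begin{lemma}\label{lem:power}
For $m\ge1$, after one suspension, $\phi_m=1+\epsilon+\dots+\epsilon^{m-1}$ in the abelian group $[\Sigma T,\Sigma T]$.
\end{lemma}
\begin{proof}
Point $\PP^1$ at $\infty$. For $i=0,1$, identify it with $T_i=\PP^1/(\PP^1\sm i)$ by the quotient map, which is an equivalence. Note that $T_0=T$. Monic polynomials of the same positive degree give homotopic pointed self-maps of $\PP^1$, by linear interpolation. So $\phi_{m+1}$ is represented by $u^m(u-1):\PP^1\to T$, which factors as
\[ \PP^1\xrightarrow{\ c\ }\PP^1/(\PP^1\sm\{0,1\})=T_0\vee T_1\longrightarrow T. \]
By excision, a homotopy on $T_i$ with parameter $t$ need only be defined near $\{u=i\}$. On $T_0$, the homotopy $u^m(tu-1)$ deforms the second map to $\epsilon\phi_m$. On $T_1$, the homotopy $(1+t(u-1))^m(u-1)$ deforms it to $u-1$, which represents the identity. Both projections of $c$ represent the identity, so $\Sigma c$ induces the usual addition, by the Eckmann--Hilton argument. Thus $\phi_{m+1}=\epsilon\phi_m+1$ after suspension.
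\end{proof}

For an unpointed space $Z$, let $\widetilde\Sigma Z$ be the homotopy cofibre of $Z_+\to S^0$. For example, $\widetilde\Sigma(\A^2\sm0)\simeq T^2$. Let $Q$ be the quadric $uu'+vv'=1$. The projection $\pi=(u,v):Q\to\A^2\sm0$ is an affine bundle.

\begin{lemma}\label{lem:cusp}
Let $a,b$ be coprime positive integers, and let $\Gm$ act on $Q$ so that $u,v,u',v'$ have weights $a,b,-a,-b$. There is a morphism $\gamma=(f,g):Q\to\A^2\sm0$, with $f$ of weight $ab$ and $g$ of weight $1$, such that $\Sigma\widetilde\Sigma\gamma$ is an equivalence.
\end{lemma}
\begin{proof}
Put $f=u^b-v^a$. Both $u$ and $v$ are units in the graded ring $\OO(Q)/(f)$. Choose integers $i,j$ with $ia+jb=1$, and lift $u^iv^j$ to an element $g\in\OO(Q)$ of weight $1$. Modulo $f$, the element $g$ is a unit with $g^a\equiv u$ and $g^b\equiv v$. In particular $\gamma=(f,g)$ avoids the origin.

Adding a multiple of one coordinate to the other does not change the homotopy class of a map to $\A^2\sm0$. For the same reason, the rotation $(u,v)\mapsto(v,-u)$ is homotopic to the identity. Therefore
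\[ (f,g^a)\sim(f,u)\sim(-v^a,u)\sim(u,v^a),\qquad (f,g^b)\sim(f,v)\sim(u^b,v)\sim(u,v^b), \]
where the very last step is conjugation by the rotation. So the self-map $\Gamma=\widetilde\Sigma(\gamma\pi^{-1})$ of $T^2$ satisfies
\[ (1\wedge\phi_m)\circ\Gamma=1\wedge\phi_m\qquad\text{for } m=a,b. \]

Make the abelian group $[\Sigma T^2,\Sigma T^2]$ a module over the polynomial ring $\Z[t]$, with $t$ acting by postcomposition with $\Sigma(1\wedge\epsilon)$. Precomposition with a suspension is additive, so the classes $\alpha$ with $\alpha\circ\Sigma\Gamma=\alpha$ form a submodule. By Lemma \ref{lem:power}, it contains $(1+t+\dots+t^{m-1})\cdot\id$ for $m=a,b$. These two polynomials generate the unit ideal of $\Z[t]$, by the Euclidean algorithm on $(a,b)$. So the submodule contains $\id$, which says that $\Sigma\Gamma=\id$.
\end{proof}

\begin{proposition}\label{pr:exchange}
Let $E,E'$ be vector bundles on $B$ of rank at least $2r+2$, with $[E]-[E']\in\Lambda$. Then $E$ is reducible if and only if $E'$ is.
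\end{proposition}
\begin{proof}
By stability, each class in $K_0(B)$ of rank at least $2r$ is represented by a unique bundle. We may therefore assume that $[E]-[E']$ is a single generator \eqref{eq:generators}. It then equals $[G]-[G']$, where $G,G'$ are the two sides of an exchange \eqref{eq:moves}. By stability again, $[E]-[G]$ is the class of a bundle $W$ of positive rank, and $E\cong G\oplus W$ and $E'\cong G'\oplus W$.

For a smooth $B$-scheme $S$ and an open subscheme $U\subset B$, let $\Theta(S,U)$ be the homotopy cofibre of
\[ \Thom(W|_{S\times_BU})\to\Thom(W|_U). \]
This is functorial in both variables and satisfies Mayer--Vietoris in $U$. The identity $\Thom(G\oplus W)=\Thom(W|_G)/\Thom(W|_{G\sm0})$ shows that $\Theta(G\sm0,U)\simeq\Thom(E|_U)$, naturally in $U$. The same holds for $G'$ and $E'$. So it suffices to connect $G\sm0$ and $G'\sm0$ by $B$-morphisms that induce equivalences on $\Theta(-,U)$ for all $U$: the cases $U=B$ and $U=B\sm F$ then identify $c_E$ with $c_{E'}$.

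For the first exchange, passing to the dual basis is an isomorphism $M\sm0\cong M^{-1}\sm0$ over $B$. For the second, twist the equivariant maps $\pi$ and $\gamma$ by the $\Gm$-torsor $M\sm0$ to obtain
\[ (M^a\oplus M^b)\sm0\longleftarrow Q_M\longrightarrow(M^{ab}\oplus M)\sm0. \]
If $M$ and $W$ are trivial over $U$, the induced maps on $\Theta(-,U)$ are $\widetilde\Sigma\pi$ and $\widetilde\Sigma\gamma$, smashed with $U_+\wedge T^{\operatorname{rank}W}$. That space is a suspension, so both maps are equivalences by Lemma \ref{lem:cusp}. Mayer--Vietoris gives the same conclusion for all $U$.
\end{proof}

\subsection{A collapse map}

\begin{proposition}\label{pr:collapse}
The bundle $\nu=\Hom(\OO^r,\OO^r/\ell)$ on $B$ is reducible.
\end{proposition}
\begin{proof}
Let $X$ be the scheme of pairs $(A,C)$ of $r\times r$ matrices with $\tr(CA)=1$, modulo the action $(tA,t^{-1}C)$ of $\Gm$. It is an affine bundle over $\PP^{r^2-1}$. Consider the closed subschemes
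\[ H=\{\tr A=0\},\qquad Y=\{A\text{ has rank one and }C(\im A)\subset\im A\}. \]
On $Y$, the matrix $C$ acts on $\im A$ by a scalar $c$ with $c\tr A=1$. So $Y$ is disjoint from $H$. On $X\sm H$ we normalize $\tr A=1$, and $Y$ becomes $\{(e,C)\mid e\in B,\ (C-1)e=0\}$. This is a vector bundle over $B$.

The normal bundle of $B$ in the space of matrices of trace $1$ is $\Hom(\ker e,\OO^r/\ell)$. Inside the preimage of $B$ in $X\sm H$, the subscheme $Y$ is cut out transversally by the section of $\Hom(\ell,\OO^r/\ell)$ that $C$ induces. Since $Y$ is affine and $\ker e\oplus\ell=\OO^r$, the normal bundle of $Y$ in $X$ is the pullback of $\nu$. Let $Y_0\subset Y$ be the preimage of $F$. Purity identifies $c_\nu$ with the second of the quotient maps
\[ X/H\to X/(X\sm Y)\to X/(X\sm Y_0). \]
It therefore suffices to show that the inclusion $H\to X\sm Y_0$ is an equivalence.

The subscheme $Y_0\subset X$ is defined by the vanishing of the coordinates $A_{ij}$ and $C_{i1}$ with $i\ge2$. This list contains exactly one factor from each term of $\tr(CA)=\sum A_{ij}C_{ji}$ other than $A_{11}C_{11}$. Call the listed coordinates $u_k$ and their partners $v_k$. The equation of $X$ reads
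\[ A_{11}C_{11}+\sum_k u_kv_k=1, \]
and $\tr A-A_{11}$ is a linear form in the $u_k$. The open sets $U_k=\{u_k\ne0\}$ cover $X\sm Y_0$. On $U_k$, normalize $u_k=1$ and eliminate $v_k$. This exhibits $U_k$ as an affine space with coordinates $\tr A$, $C_{11}$ and $u_j,v_j$ for $j\ne k$. Hence every intersection $U$ of these open sets is $(U\cap H)\times\A^1$, with $\tr A$ as the last coordinate. Mayer--Vietoris finishes the proof.
\end{proof}

\section{Application to Stiefel varieties}\label{sec:application}

For a vector bundle $E$ on a smooth scheme $U$, let $S(E)=(\OO\oplus E)\sm0$, with fibre coordinates $(\lambda,w)$. Embed $U$ in it as the section $(1,0)$, and put $K(E)=\{w\ne0\}\cup\{\lambda=1\}$. The first piece of $K(E)$ deformation retracts onto its intersection with the second, which is a copy of $E$. So $U\to K(E)$ is an equivalence. Using excision, we obtain an equivalence, natural in $U$,
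\begin{equation}\label{eq:sphere}
S(E)/U\xrightarrow{\ \simeq\ }S(E)/K(E)=\Gm\wedge\Thom(E).
\end{equation}
Taking $U$ to be a point and writing $\lambda$ as the \emph{last} coordinate, we get a contractible subspace $K_m\subset\A^m\sm0$ and an equivalence
\[ \kappa_m:\A^m\sm0\to(\A^m\sm0)/K_m=T^{m-1}\wedge\Gm. \]
The subspace $K_m$ contains the open set where the first $m-1$ coordinates do not all vanish.

\begin{proposition}\label{pr:section}
Let $n>r$. If $E=L^{\oplus(n-r)}$ is reducible, then $\rho:V_r(\A^n)\to V_1(\A^n)$ has a right inverse over $\Z$.
\end{proposition}
\begin{proof}
Put $D=S(E)/\big(B\cup S(E|_{B\sm F})\big)$. By \eqref{eq:sphere}, the quotient map $S(E)/B\to D$ is equivalent to $\Gm\wedge c_E$. So it has a right inverse $\sigma$ in the homotopy category.

Let $V'$ be the scheme of $n\times r$ matrices of rank $r$. Viewing $E$ as $\Hom(\ell,\OO^{n-r})$, define
\[ \Phi:S(E)/B\to V',\qquad (e,\lambda,w)\mapsto\begin{bmatrix}1-e+\lambda e\\ we\end{bmatrix}. \]
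This matrix has rank $r$ because $(\lambda,w)\neq0$, and it is constant on $B$. Let $h:S(E)/B\to\A^n\sm0$ be its first column. The first $r$ entries of $h$ form the vector $\delta-(1-\lambda)e\delta$, which can vanish only if $\delta\in\im e$, that is, over $F$. Therefore $\kappa_nh$ factors through a map
\[ \bar h:D\to T^{n-1}\wedge\Gm. \]

We claim that $\bar h$ is an equivalence. Over the chart of $\PP^{r-1}$ where $\ell$ has a basis vector $(1,v)$ with $v\in\A^{r-1}$, the affine bundle $B\to\PP^{r-1}$ has a section: take $e$ to have first column $(1,v)$ and all other columns zero. By excision and homotopy invariance, this section gives an equivalence
\[ T^{r-1}\wedge(\A^{n-r+1}\sm0)\xrightarrow{\ \simeq\ } D, \]
where the second factor has coordinates $(\lambda,w)$ and basepoint $(1,0)$. On this space, $\bar h$ is the case $t=1$ of
\[ (v,\lambda,w)\mapsto\kappa_n\big(\lambda,\ (t\lambda-1)v,\ w\big). \]
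The formula defines a homotopy, since the first $r$ coordinates do not all vanish if $v\ne0$ or $\lambda=1$. At $t=0$ it is $T^{r-1}\wedge\kappa_{n-r+1}$, up to the sign of $v$ and the order of the coordinates. This proves the claim.

Since $\kappa_nh\sigma=\bar h$, the map $h\sigma$ is invertible in the homotopy category. Then $\Phi\sigma(h\sigma)^{-1}$ is a right inverse there to the first-column map $V'\to\A^n\sm0$. Forgetting $C$ gives affine bundles $V_r(\A^n)\to V'$ and $V_1(\A^n)\to\A^n\sm0$. Hence $\rho$ has a right inverse $\tau$ in the homotopy category.

Let $P_r$ be the vector bundle $\ker C$ on $V_r(\A^n)$, so that $\rho^*P_1\cong\OO^{r-1}\oplus P_r$. By representability, composing $\tau$ with a classifying map of $P_r$ yields a bundle $P'$ on $V_1(\A^n)$. Adding a trivial summand is induced by a map of Grassmannians, so $\rho\tau=\id$ implies $P_1\cong\OO^{r-1}\oplus P'$. Thus the tautological pair $(A,C)$ on $V_1(\A^n)$ gives
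\[ \OO^n=\im A\oplus\ker C\cong\OO\oplus\OO^{r-1}\oplus P'. \]
The inclusion of $\OO\oplus\OO^{r-1}$ and the projection onto it are matrices with first column $A$ and first row $C$, respectively. They define a morphism of schemes $V_1(\A^n)\to V_r(\A^n)$ that is right inverse to $\rho$.
\end{proof}

We can now assemble the proof of the theorem from the introduction.

\begin{mainagain}
Let $2\le r\le n$. If $b_r\mid n$, then $\rho:V_r(\A^n)\to V_1(\A^n)$ has a right inverse over $\Z$, and hence over every commutative ring. Over a field of characteristic $0$, it has a right inverse only if $b_r\mid n$.
\end{mainagain}
\begin{proof}
Suppose $b_r\mid n$. If $r=2$, then $n$ is even and there is a classical formula. With $J$ the standard symplectic matrix, adjoin the column $JC^{\mathsf T}$ to $A$ and the row $(JA)^{\mathsf T}$ to $C$.

If $r\ge3$, then $3\cdot2^{r-1}$ divides $b_r$, so $n\ge\max\{r^2,3r+2\}$. The bundles
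\[ E=L^{\oplus(n-r)},\qquad E'=\nu\oplus\OO^{n-r^2} \]
both have rank $n-r\ge2r+2$. Since $[\nu]=r^2-rL^{-1}$, Proposition \ref{pr:james} gives
\[ [E]-[E']=n(L-1)-r(L-L^{-1})\in\Lambda. \]
The bundle $E'$ is reducible by Proposition \ref{pr:collapse}, so $E$ is reducible by Proposition \ref{pr:exchange}. Proposition \ref{pr:section} supplies the right inverse.

The converse is the previously known direction \cite{Raynaud}. A right inverse over a field of characteristic $0$ is defined over a finitely generated subfield, and so gives one over $\C$. On complex points, $\rho$ is homotopy equivalent to the fibration $U(n)/U(n-r)\to S^{2n-1}$, which therefore has a section. This forces $b_r\mid n$, by \cite{AT}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:modules}]
An isomorphism $P\oplus R\cong R^n$ exhibits $P$ as the pullback of $P_1$ along an $R$-point of $V_1(\A^n)$. This point lifts to $V_r(\A^n)$ by the theorem, and $\rho^*P_1\cong\OO^{r-1}\oplus P_r$.
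\end{proof}

\end{document}
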